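\documentclass[12pt]{amsart}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newcommand{\db}{\overline{\partial}_{b}}
\newcommand{\dbs}{\overline{\partial}_{b}^{*}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sA}{\mathsf{A}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The complex Green operator: embeddability]{The complex Green operator on abstract CR-manifolds: compactness and embeddability}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a compact connected CR-manifold of CR-dimension $n\geq 2$ and any positive codimension, on which $\db$ satisfies compactness estimates for $(0,q)$-forms, $1\leq q\leq n-1$, is pseudoconvex, of hypersurface type, and embeddable in some $\C^{N}$. If only the complex Green operator on functions is assumed compact, embeddability is equivalent to pseudoconvexity, and also to definiteness of the Levi form at a single covector; when $n=1$, it always holds. This extends theorems of Boutet de Monvel, Burns, Kohn, and Christ, and it answers a question of Straube. The method also solves the Levi problem for smooth pseudoconvex domains in complex manifolds under the assumption of compactness in the $\overline{\partial}$-Neumann problem.
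\end{abstract}

\maketitle

\section{Introduction}\label{intro}
A CR-manifold is called embeddable if it is CR-equivalent to a CR-submanifold of some $\C^{N}$. The general theory may be found in \cite{Boggess91, ChenShaw01}. On a compact CR-manifold $M$, the main tool for producing CR-functions is the $\db$-complex, and one would like to know which estimates for this complex produce enough of them for an embedding. The subject of this paper is the role of compactness estimates in this problem.

Boutet de Monvel proved that compact strictly pseudoconvex CR-manifolds of dimension at least five are embeddable (\cite{BdM75}). In dimension three, embeddability is equivalent to $\db$ having closed range (\cite{Burns79, Kohn85, Kohn86}), and Christ showed that closed range still suffices when $M$ is pseudoconvex and of finite type (\cite{Christ89}, see also \cite{HsiaoSavale22}). In all these cases the complex Green operator is compact. The proofs use a good deal more, however: the CR-functions come from peak functions or kernel estimates that are fitted to the geometry at a point. For weakly pseudoconvex manifolds of higher dimension there is by now a substantial $L^{2}$-theory (\cite{Nicoara06, Raich10, Straube12, KPZ12, KhanhRaich20}), but embedding results have required restrictive assumptions, such as finite type together with a Levi form of corank at most one (\cite{Cho02}). Straube asked in \cite{Straube12} whether compactness by itself has a bearing on embeddability, and he identified the separation of points as the difficulty. He also left open what becomes of compactness on submanifolds of $\C^{N}$ that are not of hypersurface type. The first question has been sharpened by a recent example of Wang, Yuan, and Zhang (\cite{WYZ26}), in which the Green operator is compact although $M$ contains an analytic disc. Compactness thus provides neither peak functions nor bounded plurisubharmonic weights with large Hessians.

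We show that it nevertheless yields an embedding. Assume that the Green operator on functions is compact; this is weaker than a compactness estimate for $(0,1)$-forms, and it is meaningful in all dimensions and codimensions. Then $M$ is embeddable if and only if it is pseudoconvex of hypersurface type, and this happens as soon as the Levi form is definite at one covector (Theorem \ref{main} in section \ref{comp}). If compactness estimates hold at all intermediate form levels, no geometric hypothesis is needed at all. As for the second question, a compact CR-submanifold of $\C^{N}$ that is not of hypersurface type, or not pseudoconvex, never satisfies a compactness estimate for $(0,1)$-forms.

The proof has two parts. In the first, compactness is used to define Toeplitz operators on the space of CR-functions. A symbol supported in a small ball of the characteristic set has nonzero index where the Levi form is positive definite, and index zero where it has a negative eigenvalue. Since the ball can be moved around, the Levi form cannot change sign. The index is computed by comparison with an elliptic operator, an idea that goes back to Boutet de Monvel (\cite{BdM79}, compare also \cite{BDT89}). In the second part, CR-functions with prescribed jets are constructed. The usual device for this purpose is a singular weight, which a compactness estimate does not tolerate. What it does tolerate is an arbitrary perturbation of order zero. We therefore encode the vanishing conditions in such a perturbation, by means of a Koszul complex (as in \cite{Hormander67}). The functions defining this complex are not CR, and the differential has to be corrected in the manner of the twisted complexes and superconnections of \cite{ToledoTong78, Block10}. No embedding is assumed, not even locally.

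The second part works equally well on domains. In section \ref{Levi}, we use it to show that a smooth relatively compact pseudoconvex domain in a complex manifold is holomorphically convex if its $\overline{\partial}$-Neumann problem satisfies a compactness estimate.

\section{CR-manifolds and $\db$}\label{CR}
Throughout, $M$ is a smooth compact connected manifold without boundary, and $T^{1,0}(M)$ is an involutive subbundle of $\C T(M)$, of rank $n\geq 1$, that meets its conjugate $T^{0,1}(M)$ only in the zero section. We write $\dim(M)=2n+d$ and assume that the codimension $d$ is at least one; $M$ is of hypersurface type if $d=1$. The characteristic set $\Sigma$ consists of the nonzero real covectors that annihilate $T^{1,0}(M)$. The Levi form at $\xi\in\Sigma$ is the Hermitian form
\begin{equation}\label{levi}
\mathcal{L}_{\xi}(L,L')=i\,\xi\big([L,\overline{L'}]\big)\;,\qquad L,L'\in T^{1,0}(M)\;.
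\end{equation}
Note that the right hand side is the principal symbol of $[L,\overline{L'}]$. We call $M$ pseudoconvex if $d=1$ and near each point there is a section $\theta$ of $\Sigma$ with $\mathcal{L}_{\theta}\geq 0$. As in \cite{Straube12}, the existence of a global section is not part of the definition.

The $(0,q)$-forms, or forms at level $q$, are the sections of $\Lambda^{0,q}=\Lambda^{q}(T^{0,1}(M))^{*}$. Cartan's formula defines $\db$ as an odd derivation of the algebra of these forms, and $\db^{2}=0$. Fix a Hermitian metric on $T^{1,0}(M)$ and a smooth positive density on $M$, and let $\dbs$ be the adjoint. In a local orthonormal frame $L_{1},\dots,L_{n}$ with dual frame $\omega_{1},\dots,\omega_{n}$, we have for $u=\sum'_{J}u_{J}\overline{\omega}^{J}$, up to terms of order zero,
\begin{equation}\label{local}
\db u=\sideset{}{'}\sum_{|J|=q}\sum_{j=1}^{n}\overline{L_{j}}u_{J}\;\overline{\omega_{j}}\wedge\overline{\omega}^{J}\;,\qquad
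\dbs u=-\sideset{}{'}\sum_{|K|=q-1}\sum_{j=1}^{n}L_{j}u_{jK}\;\overline{\omega}^{K}\;.
\end{equation}
Set $D=\db+\dbs$, so that $\Box_{b}=D^{2}$ and $\|Du\|^{2}=\|\db u\|^{2}+\|\dbs u\|^{2}$. The principal symbol $\gamma(\xi)$ of $D$ is Clifford multiplication by the restriction of $\xi$ to $T^{0,1}(M)$; it is invertible off $\Sigma$. For a smooth form $v$ at level $q\geq1$ that is supported in the domain of the frame, the usual integration by parts (\cite{ChenShaw01}, chapter 8) gives
\begin{equation}\label{basic}
\|Dv\|^{2}=\|\overline{L}v\|^{2}+\re\sideset{}{'}\sum_{K}\sum_{j,k}\big([L_{j},\overline{L_{k}}]v_{jK},v_{kK}\big)+O\big(\|\overline{L}v\|\,\|v\|+\|v\|^{2}\big)\;,
\end{equation}
where $\|\overline{L}v\|^{2}=\sum'_{J}\sum_{j}\|\overline{L_{j}}v_{J}\|^{2}$. For a function $v$, with the same kind of error,
\begin{equation}\label{basic0}
\|\overline{L_{1}}v\|^{2}=\|L_{1}v\|^{2}-\re\big([L_{1},\overline{L_{1}}]v,v\big)+O\big(\|\overline{L}v\|\,\|v\|+\|v\|^{2}\big)\;.
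\end{equation}

An `operator of order $k$' is a classical pseudodifferential operator between Hermitian bundles over $M$, and $\WF(B)$ is the essential support of $B$. We use the standard calculus, including the sharp G{\aa}rding inequality for systems: $\re(Bu,u)\geq -C\|u\|^{2}$ if $B$ has order one and its principal symbol is positive semidefinite (\cite{Hormander85}, section 18.1). On each bundle we fix a selfadjoint operator $E\geq 1$ of order one with scalar principal symbol $|\xi|$, preserving the level of forms. The norm in the Sobolev space $W^{s}$ is $\|u\|_{s}=\|E^{s}u\|$. If $\sD$ has order one, $\dom(\sD)$ is the space of $u\in L^{2}$ with $\sD u\in L^{2}$, provided with the graph norm. Smooth sections are dense in it, by Friedrichs' lemma. In particular, $D$ is selfadjoint.

\section{Compactness and embeddability}\label{comp}
A compactness estimate is said to hold at level $q$ if for each $\varepsilon>0$ there is $C_{\varepsilon}$ with
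\begin{equation}\label{compest}
\|u\|\leq\varepsilon\big(\|\db u\|+\|\dbs u\|\big)+C_{\varepsilon}\|u\|_{-1}
\end{equation}
for all $(0,q)$-forms $u\in\dom(D)$. Equivalently, at this level $\dom(D)$ embeds compactly into $L^{2}$. On functions, \eqref{compest} is too much to ask, because $\ker(\db)$ may be infinite dimensional. Let $S$ be the Szeg\H{o} projection onto this kernel. We say that \emph{$G_{0}$ is compact} if $\Box_{b}$, acting on the functions orthogonal to $\ker(\db)$, has a compact inverse. This is the same as saying that
\begin{equation}\label{G0}
I-S:\dom(\db)\longrightarrow L^{2}(M)\quad\text{is compact}\;.
\end{equation}
It implies that $\db$ has closed range on functions. On the orthogonal complements of their kernels, $\dbs\db$ and $\db\dbs$ are unitarily equivalent. Hence a compactness estimate at level one implies that $G_{0}$ is compact.

Our main result is the following.
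\begin{theorem}\label{main}
Let $M$ be a smooth compact connected CR-manifold of CR-dimension $n\geq1$ and codimension $d\geq 1$. Assume that $G_{0}$ is compact. Then the following conditions are equivalent:

\noindent (i) $M$ is embeddable;

\noindent (ii) the Levi form is positive definite at some $\xi\in\Sigma$;

\noindent (iii) $M$ is of hypersurface type and pseudoconvex;

\noindent (iv) a compactness estimate holds at each level $q$ with $1\leq q\leq n-1$.
\end{theorem}
In particular, a compact pseudoconvex CR-manifold with a compactness estimate for $(0,1)$-forms is embeddable. The theorems of Boutet de Monvel, Burns, Kohn, and Christ quoted in the introduction are special cases, as subelliptic estimates make $G_{0}$ compact there (for dimension three, see \cite{Kohn85}). Condition (iv) is vacuous when $n=1$, and it implies that $G_{0}$ is compact when $n\geq 2$. This gives a statement whose hypothesis is purely spectral.
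\begin{corollary}\label{spectral}
Let $M$ be compact and connected, of any codimension $d\geq1$. Suppose that $n\geq 2$ and compactness estimates hold at the levels $1,\dots,n-1$, or that $n=1$ and $G_{0}$ is compact. Then $M$ is of hypersurface type, pseudoconvex, and embeddable.
\end{corollary}
For submanifolds, the implication (i) $\Rightarrow$ (iii) shows that the setting of \cite{Raich10, Straube12} is the only one in which $(0,1)$-forms can satisfy \eqref{compest}.
\begin{corollary}\label{submanifold}
Let $M\subset\C^{N}$ be a compact connected CR-submanifold of positive CR-dimension. If $G_{0}$ is compact, in particular if a compactness estimate holds at level one, then $M$ is of hypersurface type and pseudoconvex.
\end{corollary}
The embedding is obtained from an interpolation result. We call a function or form flat on a set if it vanishes there to infinite order.
\begin{proposition}\label{jets}
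Let $M$ be pseudoconvex, and let $G_{0}$ be compact. Let $Z\subset M$ be finite, $k\geq 0$, and let $g$ be a smooth function such that $\db g$ is flat on $Z$. Then there is a CR-function $F\in C^{\infty}(M)$ with the same $k$-jet as $g$ at every point of $Z$.
\end{proposition}
We first dispose of the question of orientability.
\begin{lemma}\label{orient}
If $G_{0}$ is compact, the Levi form does not vanish identically over any nonempty open subset of $M$. If moreover $M$ is pseudoconvex, then $\Sigma$ has two components $\Sigma^{+}$ and $\Sigma^{-}=-\Sigma^{+}$, with $\mathcal{L}_{\xi}\geq 0$ on $\Sigma^{+}$.
\end{lemma}
\begin{proof}
Over an open set where the Levi form vanishes, $T^{1,0}(M)\oplus T^{0,1}(M)$ is involutive. By Frobenius' theorem, there is locally a real function $t$ with $dt\neq 0$ that is annihilated by this bundle. Choose a $(0,1)$-form $\alpha$ supported there with $\dbs\alpha\neq 0$. The functions $\dbs(e^{ikt}\alpha)=e^{ikt}\dbs\alpha$, $k\in\mathbb{N}$, are orthogonal to $\ker(\db)$ and bounded in $\dom(\db)$. They tend to zero weakly, but have constant norm. This contradicts \eqref{G0}. If $M$ is pseudoconvex, two local sections of $\Sigma$ with nonnegative Levi form differ by a nowhere vanishing factor. The Levi form vanishes on the open set where this factor is negative, so that set is empty.
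\end{proof}

\emph{Remark 1}: Compactness cannot be weakened to closed range, as the Levi flat manifold $\C\mathbb{P}^{n}\times S^{1}$ shows. Also, the conditions in Theorem \ref{main} can fail even though $G_{0}$ is compact. The quadric $|z_{0}|^{2}+|z_{1}|^{2}+|z_{2}|^{2}=|z_{3}|^{2}+|z_{4}|^{2}+|z_{5}|^{2}$ in $\C\mathbb{P}^{5}$ has Levi signature $(2,2)$, and so satisfies a subelliptic estimate at level one, but not (ii).

\vspace{0.1in}
\emph{Remark 2}: That a nondegenerate Levi form of the wrong signature obstructs estimates and solvability is classical; see \cite{BHN02} for global consequences on embedded manifolds. Corollaries \ref{spectral} and \ref{submanifold} involve no nondegeneracy assumption. For domains in $\C^{N}$, pseudoconvexity is characterized in terms of the spectrum of the $\overline{\partial}$-Neumann Laplacian in \cite{Fu05}.

\vspace{0.1in}
\emph{Remark 3}: Under the conditions of Theorem \ref{main}, $M$ contains no compact complex curve, in contrast to the discs in \cite{WYZ26}. Moreover, $M$ is the smooth boundary of a complex manifold, since by a theorem of Baracco this holds for all compact orientable pseudoconvex CR-submanifolds of $\C^{N}$ of hypersurface type (see \cite{BiardStraube17}, Corollary 1).

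\vspace{0.15in}
Theorem \ref{main} is proved in sections \ref{index} and \ref{embed}, after the preparations in the next section.

\section{Microlocal estimates}\label{micro}
Let $\sD$ be an operator of order one. We say that $\sD$ is \emph{compact at} a nonzero covector $\xi$ if some operator of order zero that is elliptic at $\xi$ is compact from $\dom(\sD)$ to $L^{2}$. This condition is open in $\xi$, it holds where the symbol of $\sD$ is injective, and it is not affected by adding terms of order zero to $\sD$. By a microlocal partition of unity, an operator $B$ of order zero is compact on $\dom(\sD)$ whenever $\sD$ is compact at all points of $\WF(B)$. In particular, if $\sD$ is compact everywhere, then $\dom(\sD)$ embeds compactly into $L^{2}$.

Parts (a) and (b) of the next lemma are well known. The splitting in (c) is Kohn's (\cite{Kohn85}); for the passage between form levels in the presence of a compactness estimate, compare \cite{BiardStraube19}.
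\begin{lemma}\label{levels}
(a) If $\mathcal{L}_{\xi}$ is positive definite, $D$ is compact at $\xi$ at all levels $q\geq1$.

\noindent (b) If $\mathcal{L}_{\xi}$ has a negative eigenvalue, $D$ is compact at $\xi$ at level $0$. If it has a positive eigenvalue, $D$ is compact at $\xi$ at level $n$.

\noindent (c) If $M$ is pseudoconvex and $G_{0}$ is compact, then $D$ is compact on $\Sigma^{+}$ at the levels $q\geq 1$, and on $\Sigma^{-}$ at the levels $q\leq n-1$.
\end{lemma}
\begin{proof}
In a local frame, consider the conjugate linear star operator $u_{J}\overline{\omega}^{J}\mapsto\pm\overline{u_{J}}\,\overline{\omega}^{J^{c}}$. By \eqref{local}, it interchanges $\db$ and $\dbs$, up to signs and terms of order zero (compare \cite{Straube12}, Lemma 1). Conjugation reverses covectors. So $D$ is compact at $\xi$ at level $q$ if and only if it is compact at $-\xi$ at level $n-q$, and we need only prove (a) and the first halves of (b) and (c).

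Let $B$ have order zero and scalar principal symbol, be elliptic at $\xi$, and have its kernel supported in a chart and $\WF(B)$ in a small conic neighborhood of $\xi$. For a smooth form $u$ put $v=Bu$; then $\|Dv\|+\|v\|\leq C(\|Du\|+\|u\|)$. In case (a), the symbol of the matrix $([L_{j},\overline{L_{k}}])$ is positive definite on $\WF(B)$. In case (b), we choose the frame so that the symbol of $-[L_{1},\overline{L_{1}}]$ is positive there. G{\aa}rding's inequality and \eqref{basic} or \eqref{basic0} give $\|v\|_{1/2}\leq C(\|Du\|+\|u\|)$, which proves these cases.

In case (c), let $T$ be a real vector field on which $\Sigma^{+}$ is positive. Modulo the fields $L_{j}$ and $\overline{L_{j}}$, whose contributions can be included in the error term of \eqref{basic}, we have $[L_{j},\overline{L_{k}}]=-ic_{jk}T$ with $(c_{jk})\geq 0$. The symbol of $-iT$ is positive on $\WF(B)$. The sharp G{\aa}rding inequality therefore yields
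\begin{equation}\label{Lbar}
\|\overline{L}v\|\leq C\big(\|Du\|+\|u\|\big)\;.
\end{equation}
Now let $u_{\nu}$ be smooth forms that tend to zero weakly in $\dom(D)$, and set $v_{\nu}=Bu_{\nu}$. Fix $J$, and let $g_{\nu}$ be the coefficient of $\overline{\omega}^{J}$ in $v_{\nu}$. We have to show that $\|g_{\nu}\|\to 0$. By \eqref{Lbar} and \eqref{G0},
\begin{equation}\label{almostCR}
\|S(\chi g_{\nu})-\chi g_{\nu}\|\longrightarrow 0\qquad\text{for every }\chi\in C^{\infty}(M)\;.
\end{equation}
Given $\varepsilon>0$, choose finitely many smooth $\chi_{a}\geq 0$, supported in balls of radius $\varepsilon$ about points $x_{a}$, with $\sum_{a}\chi_{a}\leq 1$ and with equality on the supports of the $v_{\nu}$. Because $q\geq 1$, there are smooth $(0,q-1)$-forms $\psi_{a}$ on $M$, bounded in $C^{2}$ independently of $a$ and $\varepsilon$, such that $\psi_{a}=0$ and $\db\psi_{a}=\overline{\omega}^{J}$ at $x_{a}$. Put $y_{\nu}=\sum_{a}S(\chi_{a}g_{\nu})\psi_{a}$. Then $\db y_{\nu}=\sum_{a}S(\chi_{a}g_{\nu})\db\psi_{a}$. On the support of $\chi_{a}$, both $\psi_{a}$ and $\db\psi_{a}-\overline{\omega}^{J}$ are $O(\varepsilon)$. So \eqref{almostCR} gives
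\[
\limsup_{\nu\to\infty}\big(\|y_{\nu}\|+\|\db y_{\nu}-g_{\nu}\overline{\omega}^{J}\|\big)\leq C\varepsilon\;,
\]
with $C$ independent of $\varepsilon$. Finally,
\[
\|g_{\nu}\|^{2}=(v_{\nu},g_{\nu}\overline{\omega}^{J})=(\dbs v_{\nu},y_{\nu})+(v_{\nu},g_{\nu}\overline{\omega}^{J}-\db y_{\nu})\;.
\]
Thus $\limsup\|g_{\nu}\|^{2}\leq C\varepsilon$, and $\varepsilon$ was arbitrary.
\end{proof}

The next lemma is the regularity theorem of Kohn and Nirenberg (\cite{KohnNirenberg65}) in the form in which we need it.
\begin{lemma}\label{KN}
(a) Let $\sD$ have order one and be compact everywhere, and let $P=\sD^{*}\sD$. If $u$ is a distribution with $Pu\in W^{s}$, then $u\in W^{s}$, and for every $N$
\begin{equation}\label{KNest}
\|u\|_{s}\leq C_{s,N}\big(\|Pu\|_{s}+\|u\|_{-N}\big)\;.
\end{equation}
The kernel of $P$ is finite dimensional and consists of smooth sections, and the inverse $P^{-1}$, extended by zero on this kernel, is continuous on $W^{s}$ for all real $s$.

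\noindent (b) Let $\Sigma=\Sigma^{+}\cup\Sigma^{-}$ be as in Lemma \ref{orient}. Let $\sD_{0}$ have order one, have injective symbol off $\Sigma$, and be compact on $\Sigma^{+}$. If $\Psi$ has order one, is elliptic on $\Sigma^{-}$, and $\WF(\Psi)\cap\Sigma^{+}=\emptyset$, then (a) applies to $P=\sD_{0}^{*}\sD_{0}+\Psi^{*}\Psi$. If $B$ has order zero and $\WF(B)\cap\Sigma^{-}=\emptyset$, then
\begin{equation}\label{microest}
\|Bu\|_{s}\leq C_{s}\big(\|\sD_{0}^{*}\sD_{0}u\|_{s}+\|u\|\big)
\end{equation}
whenever the right hand side is finite. The same holds with $\Sigma^{+}$ and $\Sigma^{-}$ interchanged.
\end{lemma}
\begin{proof}
(a) We may assume that $u\in W^{-N}$ and $-N<s$. For $0<\delta\leq 1$ let $E_{\delta}=E^{s}(1+\delta E)^{-k}$, with the integer $k$ so large that $w=E_{\delta}u\in W^{2}$. The operator
\[
(1+\delta E)^{-k}\sD(1+\delta E)^{k}-\sD=(1+\delta E)^{-k}\sum_{j=1}^{k}\binom{k}{j}\delta^{j}[\sD,E^{j}]
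\]
is bounded on each Sobolev space, uniformly in $\delta$, because $[\sD,E^{j}]$ has order $j$. Hence $E_{\delta}\sD E_{\delta}^{-1}-\sD$ is uniformly bounded on $L^{2}$, and similarly for $\sD^{*}$. It follows that
\[
\tfrac{1}{2}\|\sD w\|^{2}-C\|w\|^{2}\leq\re(E_{\delta}Pu,w)\leq\|Pu\|_{s}\|w\|\;.
\]
By compactness, $\|w\|\leq\varepsilon\|\sD w\|+C_{\varepsilon}\|w\|_{-N-s}$, and $\|w\|_{-N-s}\leq\|u\|_{-N}$. Absorbing terms and letting $\delta\to 0$ gives \eqref{KNest}. Since $P$ has compact resolvent, its kernel is finite dimensional and $P^{-1}$ is continuous on $L^{2}$. The remaining assertions follow from \eqref{KNest}, and by duality when $s<0$.

(b) The operator $\sD=(\sD_{0},\Psi)$ is compact on $\Sigma^{+}$ and has injective symbol elsewhere, so (a) applies. Choose $B_{0}$ of order zero with $\WF(I-B_{0})\cap\Sigma^{+}=\emptyset$ and $\WF(B_{0})\cap\WF(\Psi)=\emptyset$. Modulo a smoothing operator, $PB_{0}=B_{0}\sD_{0}^{*}\sD_{0}+[\sD_{0}^{*}\sD_{0},B_{0}]$. The essential support of the commutator lies off $\Sigma$, where $\sD_{0}^{*}\sD_{0}$ is elliptic. So \eqref{KNest} gives \eqref{microest} for $B_{0}$. For general $B$, write $B=BB_{0}+B(I-B_{0})$ and use ellipticity once more for the second term.
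\end{proof}

\begin{lemma}\label{szego}
Let $M$ be pseudoconvex, and let $G_{0}$ be compact. Then for $s\geq 0$ and $u\in C^{\infty}(M)$,
\[
\|u-Su\|_{s}\leq C_{s}\|\db u\|_{s+1}\;.
\]
\end{lemma}
\begin{proof}
Put $u_{0}=u-Su$ and $f=\db u$. Because the range of $\db$ is closed, $u_{0}=\dbs v$ for some $v$ in this range, and $\|v\|+\|u_{0}\|\leq C\|f\|$. As $\db v=0$, we have $\Box_{b}v=f$, and also $\Box_{b}u_{0}=\dbs f$. Choose $B$ of order zero with $\WF(B)\cap\Sigma^{-}=\emptyset$ and $\WF(I-B)\cap\Sigma^{+}=\emptyset$. By Lemma \ref{levels}(c), we may apply \eqref{microest} at level one to $v$, with the operator $E^{-1}B\dbs$ and with $s+1$ in place of $s$. This estimates $Bu_{0}$. Applying it at level zero to $u_{0}$, with $\Sigma^{+}$ and $\Sigma^{-}$ interchanged, estimates $(I-B)u_{0}$.
\end{proof}

\section{Proof of Theorem \ref{main}: the Levi form}\label{index}
In this section $G_{0}$ is compact. We prove that (i) implies (ii), and that each of (ii) and (iv) implies (iii).

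The first implication is standard. Let $F=(F_{1},\dots,F_{N})$ be an embedding by CR-functions, and let $|F|^{2}$ attain its maximum at $p$. The form $\alpha=\sum_{j}\overline{F_{j}}\,dF_{j}$ annihilates $T^{0,1}(M)$, and $\alpha+\overline{\alpha}=0$ at $p$. So $\xi=-i\alpha(p)$ is real and annihilates $T^{1,0}_{p}(M)$. For a section $L$ of $T^{1,0}(M)$, we have at $p$
\[
0\geq L\overline{L}|F|^{2}=|LF|^{2}+\overline{\alpha}([L,\overline{L}])=|LF|^{2}-\mathcal{L}_{\xi}(L,L)\;.
\]
Therefore $\xi\in\Sigma$, and $\mathcal{L}_{\xi}$ is positive definite.

Next we introduce Toeplitz operators. The set $Y=\Sigma/\mathbb{R}_{+}$ is a compact submanifold of the cosphere bundle, of dimension $2l-1$, where $l=n+d$. Let $S'$ be the orthogonal projection onto $\ker(D)$ at level $n$. If (iv) holds, then $I-S'$ is compact on $\dom(D)$ at that level, because the nonzero part of the spectrum of $\Box_{b}$ at level $n$ also occurs, with multiplicities, at level $n-1$. For the moment, let $\Pi$ stand for $S$, or for $S'$ if (iv) holds, and let all operators act on forms with values in $\C^{l}$.

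Let $A$ be an operator of order zero whose principal symbol acts on the factor $\C^{l}$ only. Then $A$ preserves $\dom(D)$, and the range of $\Pi$ lies in $\ker(D)$. So $(I-\Pi)A\Pi$ is compact. The same is true for $A^{*}$, whence
\begin{equation}\label{commutator}
[\Pi,A]\quad\text{is compact on }L^{2}\;.
\end{equation}
(On domains, the corresponding fact is in \cite{CatlinDAngelo97}.) If the symbol of $A$ vanishes on $Y$, then $A\Pi$ is compact, as one sees by approximating the symbol by symbols that vanish near $Y$. Consequently, if the symbol restricts to a map $a:Y\to U(l)$, then $\Pi A\Pi$ is a Fredholm operator on the range of $\Pi$, and its index depends only on the homotopy class of $a$.

We will only use maps $a$ that equal the identity outside a compact subset of a small coordinate ball $Y_{0}\subset Y$. Let $Y'$ be the component of $Y$ that contains $Y_{0}$. An isotopy moves $Y_{0}$ into any prescribed nonempty open subset of $Y'$. If $D$ is compact on that subset, at the level where $\Pi$ acts, then $(A-I)\Pi$ becomes compact. In view of Lemma \ref{levels}(b), we obtain
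\begin{equation}\label{vanish}
\begin{aligned}
\ind(SAS)\neq 0\;&\Longrightarrow\;\mathcal{L}_{\xi}\geq 0\text{ for all }\xi\in Y'\;,\\
\ind(S'AS')\neq 0\;&\Longrightarrow\;\mathcal{L}_{\xi}\leq 0\text{ for all }\xi\in Y'\;.
\end{aligned}
\end{equation}

Now choose $a$ so that it represents a generator of $\pi_{2l-1}(U(l))\cong\mathbb{Z}$, and extend it to a matrix valued function on the cosphere bundle. Let $\sA$ be an operator of order zero on forms of all levels that preserves the level, with principal symbol $a$ at even levels and $a^{*}$ at odd levels. We can arrange that $\WF(\sA-I)$ meets $Y$ only in $Y_{0}$.
\begin{lemma}\label{bott}
Suppose that the Levi form is positive definite on $Y_{0}$ and $\Pi=S$, or that (iv) holds and $\Pi=S\oplus S'$. Then $\ind(\Pi\sA\Pi)=\pm 1$.
\end{lemma}
\begin{proof}
Let $\Gamma=(-1)^{q}$ at level $q$. The operator $\Gamma D$ is skew adjoint. For $0\leq\delta\leq 1$ set
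\[
R_{\delta}=E(1+\delta E)^{-1}\;,\qquad P_{\delta}=R_{\delta}\sA+\Gamma D\;.
\]
We compute the index of $P_{\delta}$ for $\delta=0$ and for $\delta>0$, and then compare.

The operator $P_{0}$ has order one. Its symbol, as a map from even and odd forms to even and odd forms, is
\[
\begin{pmatrix}|\xi|\,a&\gamma\\-\gamma&|\xi|\,a^{*}\end{pmatrix}\;.
\]
As $a$ and $\gamma$ act on different factors, this matrix is invertible wherever $a$ or $\gamma$ is. So $P_{0}$ is elliptic. The matrix is the usual representative of a product in $K$-theory with compact supports (\cite{AtiyahSinger68}). One factor is the class that $a$ defines on the total space of the characteristic bundle. By the choice of $a$, it comes from a generator of the $K$-group of the open cell $\mathbb{R}_{+}\times Y_{0}$. The other factor, $\gamma$, is the Thom class of the complementary bundle $(T^{0,1}(M))^{*}$. By the Thom isomorphism, the symbol class of $P_{0}$ therefore comes from a generator of the $K$-group of an open cell in $T^{*}(M)$. Its Chern character is a class of top degree with integral $\pm1$, and the Atiyah--Singer index theorem gives
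\begin{equation}\label{AS}
\ind(P_{0})=\pm 1\;.
\end{equation}

For $\delta>0$, regard $P_{\delta}$ as an operator from $\dom(D)$ to $L^{2}$. The operator $R_{\delta}-\delta^{-1}I$ is compact on $L^{2}$. Moreover, $(\sA-I)(I-\Pi)$ is compact on $\dom(D)$. In the first case, this follows from \eqref{G0} at level zero and from Lemma \ref{levels}(a) at the other levels; in the second, $I-\Pi$ itself is compact there. Together with \eqref{commutator}, this shows that modulo compact operators,
\[
P_{\delta}\equiv\delta^{-1}\,\Pi\sA\Pi+(\delta^{-1}+\Gamma D)(I-\Pi)\;.
\]
The second summand is invertible on the range of $I-\Pi$, by skew adjointness. Hence $P_{\delta}$ is Fredholm, and
\begin{equation}\label{toeplitz}
\ind(P_{\delta})=\ind(\Pi\sA\Pi)\;,\qquad\delta>0\;.
\end{equation}

To compare \eqref{AS} and \eqref{toeplitz}, we show that, uniformly in $\delta>0$,
\begin{equation}\label{uniform}
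\|R_{\delta}u\|\leq C\big(\|P_{\delta}u\|+\|u\|\big)\;,\qquad u\in\dom(D)\;.
\end{equation}
We may take $u$ smooth, and we write $R=R_{\delta}$. The identity $[R,B]=(1+\delta E)^{-1}[E,B](1+\delta E)^{-1}$ shows that $[R,\sA]$ and $[R,\sA^{*}]$ are uniformly bounded, and that $\|[R,D]u\|\leq C\|Ru\|$. We have $\|P_{\delta}u\|^{2}=\|R\sA u\|^{2}+\|Du\|^{2}+(Ku,u)$, where
\[
K=\sA^{*}R\,\Gamma D-\Gamma DR\sA=[\sA^{*},R]\,\Gamma D+R\,(\sA^{*}\Gamma D-\Gamma D\sA)+[R,\Gamma D]\,\sA\;.
\]
The operator $\sA^{*}\Gamma D-\Gamma D\sA$ has order zero, because $D$ changes the parity of the level. Therefore
\begin{equation}\label{cross}
|(Ku,u)|\leq C\big(\|Du\|+\|Ru\|+\|R\sA u\|\big)\|u\|\;.
\end{equation}
On the other hand, the pair $(\sA,DE^{-1})$ has injective symbol, so that $\|v\|\leq C(\|\sA v\|+\|DE^{-1}v\|+\|v\|_{-1})$. Take $v=Ru$. Then $E^{-1}v=(I-\delta R)u$, and $\|\delta R\|\leq 1$. Commuting $R$ with $\sA$ and with $D$ gives
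\[
\|Ru\|\leq C\big(\|R\sA u\|+\|Du\|+\|u\|\big)\;.
\]
This and \eqref{cross} imply \eqref{uniform}. The same argument applies to $P_{\delta}^{*}$, which differs from $R\sA^{*}-\Gamma D$ by a uniformly bounded operator.

Let $V=\ker(P_{0})$ and $V'=\ker(P_{0}^{*})$; these are finite dimensional spaces of smooth forms. We claim that for small $\delta$ there is no unit vector $u_{\delta}\in\dom(D)\cap V^{\perp}$ with $P_{\delta}u_{\delta}\in V'$. Suppose there were, along a sequence $\delta\to 0$. For $y\in V'$ we have $(P_{\delta}u_{\delta},y)=(u_{\delta},P_{\delta}^{*}y)\to 0$, so $P_{\delta}u_{\delta}\to 0$. By \eqref{uniform}, the component of $u_{\delta}$ in the spectral subspace $\{E>\lambda\}$ has norm at most $C(\lambda^{-1}+\delta)$. A subsequence therefore converges in $L^{2}$. The limit is a unit vector in $V^{\perp}$ that is annihilated by $P_{0}$, which is absurd. The claim also holds for $P_{\delta}^{*}$, with $V$ and $V'$ interchanged. So for small $\delta$, the compression of $P_{\delta}$ to a map from $\dom(D)\cap V^{\perp}$ to $(V')^{\perp}$ is a Fredholm operator with trivial kernel and cokernel. Hence $\ind(P_{\delta})=\dim(V)-\dim(V')=\ind(P_{0})$.
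\end{proof}

If (ii) holds, we place $Y_{0}$ where the Levi form is positive definite. Lemma \ref{bott} and \eqref{vanish} show that $\mathcal{L}_{\xi}\geq 0$ on the whole component $Y'$. If (iv) holds, we place $Y_{0}$ anywhere. Then one of the two indices in \eqref{vanish} is not zero, and after replacing $Y'$ by $-Y'$ if necessary, we have again $\mathcal{L}_{\xi}\geq 0$ on $Y'$. In either case, $Y$ cannot be connected. For otherwise both $\mathcal{L}_{\xi}$ and $\mathcal{L}_{-\xi}=-\mathcal{L}_{\xi}$ would be nonnegative for all $\xi$, contrary to Lemma \ref{orient}. But $Y$ is a bundle of $(d-1)$-spheres over the connected manifold $M$. So $d=1$, and $Y'$ is a section of this bundle on which the Levi form is nonnegative. This is (iii).

\section{Proof of Theorem \ref{main}: the embedding}\label{embed}
We now assume that $M$ is pseudoconvex and that $G_{0}$ is compact. Condition (iv) is immediate from Lemma \ref{levels}(c). It remains to prove Proposition \ref{jets} and to deduce (i) from it.

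We begin by recalling the formal solutions used in \cite{BdM75}. Near $p\in M$, choose coordinates $x=(\zeta_{1},\dots,\zeta_{n},t)\in\C^{n}\times\mathbb{R}$ centered at $p$, such that the $\partial/\partial\overline{\zeta_{j}}$ span $T^{0,1}_{p}(M)$ and $dt(p)\in\Sigma^{+}$. Let $X_{1},\dots,X_{n}$ be the basis of $T^{0,1}(M)$ with $X_{j}\overline{\zeta_{k}}=\delta_{jk}$. By involutivity, these fields commute. For a smooth function $\varphi$, the formal series $\sum_{\alpha}(-\overline{\zeta})^{\alpha}X^{\alpha}\varphi/\alpha!$ is thus annihilated by every $X_{j}$. Applying Borel's lemma to these series for $\varphi=\zeta_{1},\dots,\zeta_{n},t$ gives smooth functions $z_{1},\dots,z_{n+1}$ near $p$ with
\begin{equation}\label{formal}
\db z_{j}\text{ flat at }p\;,\qquad (z_{1},\dots,z_{n+1})=(\zeta_{1},\dots,\zeta_{n},t)+O(|x|^{2})\;.
\end{equation}

Let $Z$, $k$, and $g$ be as in Proposition \ref{jets}. For each $p\in Z$ take the functions \eqref{formal} and a cutoff function $\rho_{p}$ that equals one near $p$, the supports being small and disjoint. Let $\phi_{1},\dots,\phi_{r}$ be a list of all the functions $\rho_{p}z_{j}^{k+1}$, together with $1-\sum_{p}\rho_{p}$. The common zero set of these functions is $Z$. They vanish to order $k+1$ there, $|\phi|$ is comparable to the $(k+1)$st power of the distance to $Z$, and the forms $\eta_{j}=\db\phi_{j}$ are flat on $Z$. We will correct a cut off version of $g$ by an element of the ideal generated by the $\phi_{j}$.

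Let $\mathcal{A}$ be the algebra of smooth sections of the exterior algebra of $(T^{0,1}(M))^{*}\oplus\C^{r}$. Its elements are sums of terms $\alpha\, e_{j_{1}}\cdots e_{j_{m}}$, where $\alpha$ is a $(0,q)$-form and $e_{1},\dots,e_{r}$ is the standard basis of $\C^{r}$. We assign the degree $q-m$ to such a term. On $M\setminus Z$ define
\[
\sigma_{j}=\frac{\overline{\phi_{j}}}{|\phi|^{2}}\;,\qquad\sigma=\sum_{j}\sigma_{j}e_{j}\;,\qquad\tau=1+\sum_{j}(\db\sigma_{j})\,e_{j}\;,\qquad U=\sigma\tau^{-1}\;.
\]
Here $\tau$ has degree zero and $\tau-1$ is nilpotent, so $U$ is well defined, of degree $-1$. (It is the Bochner--Martinelli form, written as in \cite{Andersson03}.) Near a point of $Z$, its coefficients satisfy
\begin{equation}\label{growth}
|\partial^{\beta}U|\leq C_{\beta}|x|^{-C-|\beta|}\;.
\end{equation}
Hence $\eta_{j}U$ extends smoothly to $M$. Let $\nabla$ be the odd derivation of $\mathcal{A}$, of degree one, that equals $\db$ on forms and satisfies
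\begin{equation}\label{nabla}
\nabla e_{j}=\phi_{j}+\eta_{j}U\;.
\end{equation}
It differs from $\db$, acting on the coefficients $\alpha$, by a term of order zero.
\begin{lemma}\label{square}
$\nabla U=1$ on $M\setminus Z$, and $\nabla^{2}=0$ on $M$.
\end{lemma}
\begin{proof}
Put $\vartheta=\sum_{j}\sigma_{j}\eta_{j}$. Since $\sum_{j}\sigma_{j}\phi_{j}=1$, we also have $\vartheta=-\sum_{j}\phi_{j}\db\sigma_{j}$. By \eqref{nabla},
\[
\nabla\sigma=\tau+\vartheta U\;,\qquad\nabla\tau=\vartheta-\sum_{j}(\db\sigma_{j})\,\eta_{j}U\;.
\]
Now $\sigma U=0$, because $\sigma$ is odd. So $\sigma\nabla\tau=\sigma\vartheta=-\vartheta\sigma$, and
\[
\nabla U=(\nabla\sigma)\tau^{-1}+\sigma\tau^{-2}\nabla\tau=1+\vartheta\sigma\tau^{-2}-\vartheta\sigma\tau^{-2}=1\;.
\]
It follows that $\nabla^{2}e_{j}=\eta_{j}-\eta_{j}\nabla U=0$ off $Z$, hence everywhere. As $\nabla^{2}$ is a derivation that also vanishes on forms, it is zero.
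\end{proof}
The forms, that is, the terms with $m=0$, constitute a subcomplex of $(\mathcal{A},\nabla)$. Identify the quotient with the space $\mathcal{F}$ spanned by the terms with $m\geq 1$. Denote by $\pi:\mathcal{A}\to\mathcal{F}$ the projection and by $\nabla'=\pi\nabla$ the induced differential. For $v\in\mathcal{F}$ of degree $-1$, \eqref{nabla} gives
\begin{equation}\label{ideal}
\nabla v=\nabla'v+\sum_{j}\phi_{j}v_{j}\;,
\end{equation}
where the function $v_{j}$ is the coefficient of $e_{j}$ in $v$. The point of the construction is that in degrees zero and one, $\mathcal{F}$ involves only $(0,q)$-forms with $q\geq 1$. In these degrees, the operator $\sD_{0}=(\nabla',\nabla'^{*})$ is a direct sum of copies of $D$, plus terms of order zero. By Lemma \ref{levels}(c), it satisfies the assumptions of Lemma \ref{KN}(b).

We do not have compactness on $\Sigma^{-}$, and there may be cohomology. Both problems are avoided by using data that oscillate rapidly in the direction of $\Sigma^{+}$. Call a family $f_{h}$ of smooth sections, depending on a small parameter $h>0$, \emph{negligible} if $\|f_{h}\|_{s}=O(h^{j})$ for all $s$ and $j$. Call it \emph{positive} if

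\noindent ($\alpha$) for every $j$ there is $N$ such that $\|f_{h}\|_{-N}=O(h^{j})$, and

\noindent ($\beta$) $Bf_{h}$ is negligible for every operator $B$ with $\WF(B)\cap\Sigma^{+}=\emptyset$.

\noindent Pseudodifferential operators preserve both classes. By ($\alpha$), smoothing operators take positive families to negligible ones.
\begin{lemma}\label{solve}
Let $f_{h}\in\mathcal{F}$ be a positive family of degree zero such that $\nabla'f_{h}$ is negligible. Then there are $v_{h}\in\mathcal{F}$, of degree $-1$, such that $f_{h}-\nabla'v_{h}$ is negligible.
\end{lemma}
\begin{proof}
Let $\Box=\nabla'\nabla'^{*}+\nabla'^{*}\nabla'$. In degrees zero and one, let $P=\Box+\Psi^{*}\Psi$ be as in Lemma \ref{KN}(b). Put $u_{h}=P^{-1}f_{h}$. The projection onto $\ker(P)$ is smoothing, so $Pu_{h}-f_{h}$ is negligible. The family $u_{h}$ satisfies ($\alpha$), because $P^{-1}$ is continuous on $W^{-N}$. It also satisfies ($\beta$). Indeed, $P$ is elliptic off $\Sigma^{+}$, so that any $B$ as in ($\beta$) equals $B'P$ plus a smoothing operator, with $\WF(B')\subset\WF(B)$.

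Thus $u_{h}$ and $y_{h}=\nabla'u_{h}$ are positive, and $\Psi u_{h}$ and $\Psi y_{h}$ are negligible. So $\Box u_{h}-f_{h}$ is negligible. Then $\Box y_{h}=\nabla'\Box u_{h}$ is negligible, and hence so is $Py_{h}$. By \eqref{KNest} in degree one and by ($\alpha$), $y_{h}$ is negligible. Since $\Box u_{h}=\nabla'\nabla'^{*}u_{h}+\nabla'^{*}y_{h}$, we can take $v_{h}=\nabla'^{*}u_{h}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{jets}]
By linearity, it suffices to fix $p\in Z$ and to find a CR-function whose $k$-jet is that of $g$ at $p$ and zero at the other points of $Z$. In the notation of \eqref{formal}, let $w=z_{n+1}$. Let $\chi_{h}(x)=\chi(h^{-2/3}x)$, where $\chi$ is a cutoff function that equals one near the origin. Define
\begin{equation}\label{data}
g_{h}=g\,e^{iw/h}\sum_{j=0}^{k}\frac{(-iw/h)^{j}}{j!}\;,\qquad f_{h}=g_{h}\big(\chi_{h}+(\db\chi_{h})\,U\big)\;.
\end{equation}
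Then $g_{h}$ and $g$ have the same $k$-jet at $p$, and $f_{h}$ is an element of $\mathcal{A}$ of degree zero.

On the support of $f_{h}$ we have $|x|\leq Ch^{2/3}$, and on the support of $\db\chi_{h}$ also $|x|\geq ch^{2/3}$. Using $w=t+O(|x|^{2})$ and \eqref{growth}, we find that
\begin{equation}\label{amplitude}
f_{h}=e^{it/h}b_{h}\;,\qquad|\partial^{\beta}b_{h}|\leq C_{\beta}\,h^{-C-2|\beta|/3}\;.
\end{equation}
With $\xi_{0}=dt(p)$, the Fourier transform of $f_{h}$ in these coordinates is therefore bounded by $C_{j}h^{-C}(1+h^{2/3}|\xi-\xi_{0}/h|)^{-j}$ for every $j$. For any $c>0$, this decreases faster than every power of $|\xi|+h^{-1}$ on the set $|\xi-\xi_{0}/h|\geq c/h$. As the supports shrink to $p$ and $\xi_{0}\in\Sigma^{+}$, the family $f_{h}$ is positive. Furthermore, $\nabla(\chi_{h}+(\db\chi_{h})U)=0$ by Lemma \ref{square}, so that
\[
\nabla f_{h}=(\db g_{h})\big(\chi_{h}+(\db\chi_{h})\,U\big)\;.
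\]
Each term on the right contains a factor $\db g$ or $\db w$. These are flat at $p$, hence $O(h^{j})$ for all $j$ on the support of $\chi_{h}$, with all their derivatives. Each derivative of the other factors is bounded by a power of $h^{-1}$. So $\nabla f_{h}$ is negligible.

Apply Lemma \ref{solve} to $\pi f_{h}$, and let $v_{h}$ be the resulting family. By \eqref{ideal}, $f_{h}-\nabla v_{h}$ differs by a negligible family from the function
\[
F_{h}=g_{h}\chi_{h}-\sum_{j}\phi_{j}\,v_{h,j}\;.
\]
Since $\nabla^{2}=0$, the family $\db F_{h}=\nabla F_{h}$ is negligible. Since the $\phi_{j}$ vanish to order $k+1$ on $Z$, the function $F_{h}$ has exactly the required $k$-jets on $Z$, whatever the size of $v_{h}$. By Lemma \ref{szego}, $SF_{h}$ is a smooth CR-function, and $F_{h}-SF_{h}\to 0$ in $C^{\infty}(M)$. The required jets are thus a limit of jets of smooth CR-functions. The latter form a linear subspace of a finite dimensional space, and such a subspace is closed.
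\end{proof}

Proposition \ref{jets}, with $k=1$ and $g$ equal near $p$ to one of the functions \eqref{formal}, provides a CR-map $M\to\C^{n+1}$ that is an immersion near any given point $p$. Finitely many such maps combine to an immersion of $M$, which separates all pairs of distinct points in some neighborhood of the diagonal of $M\times M$. The complement of this neighborhood is compact. By Proposition \ref{jets} with $k=0$, finitely many further CR-functions separate the pairs in it. We obtain a smooth embedding $F:M\to\C^{N}$ whose components are CR. The complex tangent spaces of $F(M)$ contain the images of the spaces $T^{1,0}_{p}(M)$, and they cannot be larger, as $\dim(M)=2n+1$. So $F$ is a CR-equivalence onto its image. This proves (i) and completes the proof of Theorem \ref{main}.

\vspace{0.15in}
\emph{Remark 4}: In \cite{BdM75}, strict pseudoconvexity is used to choose $w$ so that $e^{iw/h}$ decays rapidly away from $p$, and a cutoff then causes only a negligible error. In \eqref{data} there is no decay, and the error $g_{h}\db\chi_{h}$ is large. It lies in the ideal generated by the $\phi_{j}$, however, and it is removed within this ideal. For this reason the proof never needs to know how CR-functions can be localized near $p$.

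\section{The Levi problem}\label{Levi}
A strictly pseudoconvex domain in a complex manifold is holomorphically convex (\cite{Grauert58}), and Kohn derived this from his estimates for the $\overline{\partial}$-Neumann problem (\cite{Kohn63}). For weakly pseudoconvex domains with smooth boundary, the conclusion fails in general (\cite{Grauert63}). We show that compactness restores it.
\begin{theorem}\label{domain}
Let $\Omega$ be a relatively compact domain with smooth pseudoconvex boundary in a Hermitian manifold. Assume that the $(0,1)$-forms in $\dom(\overline{\partial})\cap\dom(\overline{\partial}^{*})$ satisfy a compactness estimate. Then finitely many holomorphic functions, smooth on $\overline{\Omega}$, embed a neighborhood of $b\Omega$ in $\overline{\Omega}$. The domain $\Omega$ is holomorphically convex, and it is a proper modification of a Stein space at finitely many points.
\end{theorem}
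\begin{proof}
The compactness estimate holds at all levels $q\geq 1$. The argument in \cite{Straube10}, Proposition 4.5, is local: in a special boundary frame, the graph norms of the $(0,1)$-forms $\sum_{j}u_{jK}\overline{\omega_{j}}$ are dominated by that of $u$, by the Kohn--Morrey formula and pseudoconvexity.

Let $Z\subset b\Omega$ be finite and $k\geq 0$. Construct $\phi_{j}$, $\mathcal{A}$, $\mathcal{F}$, and $\nabla$ as in section \ref{embed}, with $\overline{\partial}$ in place of $\db$ and with holomorphic coordinates in place of \eqref{formal}. The operator $\nabla'$ and its $L^{2}$-adjoint on $\Omega$ differ from $\overline{\partial}$ and $\overline{\partial}^{*}$ by terms of order zero, and so have the same domains. In degree zero, the form $\|\nabla'u\|^{2}+\|\nabla'^{*}u\|^{2}$ thus has the principal part and the boundary condition of the $\overline{\partial}$-Neumann problem at levels $q\geq 1$, and it satisfies a compactness estimate. By the theorem of Kohn and Nirenberg for such forms (\cite{KohnNirenberg65}, Theorems 2 and 3), the harmonic space $\mathcal{H}$ is finite dimensional, its elements are smooth on $\overline{\Omega}$, and the Green operator $G$ preserves smoothness on $\overline{\Omega}$. Suppose now that $f\in\mathcal{A}$ has degree zero, is smooth on $\overline{\Omega}$, and satisfies $\nabla f=0$ and $\pi f\perp\mathcal{H}$. Then $\pi f=\nabla'v$ with $v=\nabla'^{*}G\pi f$. By \eqref{ideal}, $f-\nabla v$ is a holomorphic function, smooth on $\overline{\Omega}$, with the same $k$-jets on $Z$ as the scalar part of $f$.

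Fix $p\in Z$ and a holomorphic germ $g$ at $p$. Choose a holomorphic function $w$ and real coordinates $x$ near $p$ such that $\Omega=\{x_{2}>0\}$ and $w=x_{1}+ix_{2}+O(|x|^{2})$. Define $f_{h}$ by \eqref{data}. Now $\nabla f_{h}=0$. On $\overline{\Omega}$, \eqref{amplitude} holds with $x_{1}$ in place of $t$, for derivatives with respect to $x_{1}$. Repeated integration by parts in $x_{1}$ shows that the projection of $\pi f_{h}$ onto $\mathcal{H}$ tends to zero. The linear map that assigns to a smooth $\nabla$-closed $f$ of degree zero the $k$-jets of its scalar part on $Z$ and the projection of $\pi f$ onto $\mathcal{H}$ has finite dimensional, hence closed, range. So there is such an $f$ with $\pi f\perp\mathcal{H}$ whose scalar part has the jet of $g$ at $p$ and zero jets at the other points of $Z$.

Thus arbitrary holomorphic jets on finite subsets of $b\Omega$ can be interpolated. As in section \ref{embed}, this yields a holomorphic map $F$, smooth on $\overline{\Omega}$, that is injective on $b\Omega$ and has injective differential at every point of $b\Omega$. It embeds a neighborhood of $b\Omega$ in $\overline{\Omega}$, and $|F|^{2}$ is strictly plurisubharmonic there. Let $\rho$ be a defining function for $\Omega$. Pseudoconvexity gives
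\[
\partial\overline{\partial}\rho(X,\overline{X})\geq-C|\rho|\,|X|^{2}-C|X|\,|\partial\rho(X)|
\]
near $b\Omega$, so that the complex Hessian of $-\log(-\rho)$ is bounded below. For large $C'$, the function $-\log(-\rho)+C'|F|^{2}$ is therefore an exhaustion of $\Omega$ that is strictly plurisubharmonic outside a compact set. A manifold with such an exhaustion is holomorphically convex and is a proper modification of a Stein space at finitely many points (\cite{Grauert58, Narasimhan62}).
\end{proof}

\providecommand{\bysame}{\leavevmode\hbox to3em{\hrulefill}\thinspace}
\end{document}
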